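\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{slem}[thm]{Sublemma}
\newtheorem{ass}[thm]{Assertion}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Out}{Out}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\title[Collapsing with bounded diameter]
{Volume collapsed manifolds which do not collapse with bounded diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20, 53C23; Secondary 57S15}
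\keywords{collapsing, minimal volume, F-structures, torus actions}

\begin{abstract}
We show that the bounded diameter form of the gap conjecture for the
minimal volume holds in dimension $n$ if and only if $n\le 3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Taking up a question of Cheeger and Rong \cite{CR1,CR2}, we investigate
whether a closed manifold of sufficiently small volume, under given bounds
on curvature and diameter, can be collapsed all the way while its curvature
and diameter stay bounded.

For a closed connected manifold $M$, let $\MinVol_D(M)$ be the infimum of
the volumes of the metrics on $M$ with sectional curvature $|K|\le 1$ and
diameter at most $D$. We say that $M$ {\em collapses with bounded diameter}
if $\MinVol_D(M)=0$ for some $D$.

\begin{thm}\label{thm:main}
For every $n\ge 4$ there is a number $D=D(n)$ with the following property.
For every $\epsilon>0$, some closed $n$-manifold $M$ satisfies
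\begin{enumerate}
 \item $\MinVol_D(M)<\epsilon;$
 \item $\MinVol_{D'}(M)>0$ for every $D'<\infty$.
\end{enumerate}
For $n\ge5$, $M$ can be taken orientable.
\end{thm}

Thus $\MinVol_D$ has no gap at zero, and enlarging the diameter bound in
the conclusion does not restore the gap. The range of dimensions is optimal
(Theorem \ref{thm:three}).

The minimal volume $\MinVol(M)$ is defined in the same way with no
condition on the diameter. Gromov \cite{Gr} conjectured that it vanishes
whenever it is smaller than a constant depending on $n$. This was proved
for $n=3$ in \cite{CG1,CG2} and for $n=4$ in \cite{Ro1}. In all dimensions,
Cheeger and Rong \cite{CR2} proved that
\begin{equation}\label{eq:CR}
  \MinVol_D(M)<\epsilon(n,D)\quad\text{implies}\quad \MinVol(M)=0 .
\end{equation}
The diameters of their metrics tend to infinity in general. Theorem
\ref{thm:main} says that this cannot be avoided. It has no bearing on
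Gromov's original conjecture, since our examples satisfy \eqref{eq:CR}.

The known positive results rest on the fact that a manifold with a pure
polarized F-structure collapses with bounded diameter \cite[Section 2]{CG1}.
A sufficiently collapsed manifold of bounded diameter has such a structure
if it is simply connected, or if its fundamental group is torsion free and
its universal cover is noncollapsed \cite{CR1}. Cheeger and Rong observed
that in general the F-structure attached to a collapsed metric need not have
a pure polarization, and for this reason they doubted that the diameter
could be kept bounded in \eqref{eq:CR}. To confirm this, one has to control
all collapsing sequences on $M$, whatever F-structures they induce. It is
not even enough to exclude all pure polarized F-structures on $M$:

\begin{thm}\label{thm:nopol}
There is a closed five-manifold which collapses with bounded diameter and
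admits no pure polarized F-structure.
\end{thm}

Our construction resembles that of Shioya and Yamaguchi \cite{SY}. They
recover a volume collapsed three-manifold by reading off fiberings from
limit spaces and gluing the resulting pieces, among which are torus bundles
capped by solid tori. We glue the same pieces over a base of higher
dimension. We take a flat $T^2$-bundle with irreducible monodromy and cap it
along the boundary with solid tori whose meridian $v$ is a long vector of
$\Z^2$. The fibers can be shrunk until $v$ has length one, and then the
volume is of order $|v|^{-2}$. The main point is that the resulting manifold
remembers $v$. A collapsing sequence of metrics gives torus actions on its
universal cover. For $n\ge5$ we identify the lattice and the monodromy of
these actions from the $\pi_1$-module $\pi_2$, and we find that one fixed
lattice vector keeps a definite length. The use of $\pi_2$ to stabilize a
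collapsing sequence goes back to Petrunin--Tuschmann \cite{PT} and
Fang--Rong \cite{FR}. They assume finiteness or vanishing conditions,
whereas our $\pi_2$ has infinite rank. For $n=4$ we use a finite normal
subgroup of $\pi_1$ instead.

Section \ref{sec:hyp} prepares the base manifolds, and Section
\ref{sec:local} describes the torus actions produced by a collapse. The
examples are glued in Section \ref{sec:glue}. In Section \ref{sec:high} we
prove Theorem \ref{thm:main} for $n\ge5$, up to a lemma established in
Section \ref{sec:lemma}. Section \ref{sec:four} treats $n=4$, and Section
\ref{sec:nopol} contains the proof of Theorem \ref{thm:nopol}. The appendix
deals with $n\le3$.

\section{Hyperbolic manifolds with geodesic boundary}\label{sec:hyp}

\begin{lem}\label{lem:base}
For every $m\ge3$ there are a compact connected orientable hyperbolic
$m$-manifold $B$ with nonempty totally geodesic boundary and a surjection
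$\rho:\pi_1(B)\to SL(2,\Z)$ which is trivial on the fundamental group of
each boundary component.
\end{lem}

\begin{proof}
Cutting one of the manifolds of \cite{Mi} along a totally geodesic
hypersurface gives a compact orientable $B_0$ with geodesic boundary. The
group $H$ of a boundary component has infinite index in $\pi_1(B_0)$. The
fundamental group of the double of $B_0$ is residually finite, and $H$ is
its fixed subgroup under the reflection. Hence $H$ is closed in the
profinite topology, and its image in some finite quotient of $\pi_1(B_0)$
has index at least four. The corresponding cover of $B_0$ has at least four
boundary components.

Let $B$ be the double of this cover along three of them. Then $B$ maps to
the graph with two vertices joined by three edges. The map is surjective on
$\pi_1$ and constant on each component of $\partial B$. Finally, the free
group of rank two maps onto $SL(2,\Z)$.
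\end{proof}

Put $\Gamma:=\pi_1(B)$. It is a torsion free non-elementary hyperbolic
group. Every automorphism of $\Gamma$ is induced by an isometry of $B$
\cite{Fr}, and therefore
\begin{equation}\label{eq:out}
   \Out(\Gamma)\ \text{is finite}.
\end{equation}

Let $\Omega$ be the set of boundary components of the universal cover
$\tilde B\subset\mathbb H^m$. Any two of them have a unique common
perpendicular. So the stabilizer of $\omega\in\Omega$, which is infinite,
acts freely on $\Omega-\{\omega\}$. In particular the $\Gamma$-orbits
$\Omega_1,\dots,\Omega_r$ are infinite. Let
\[
   P_a:=\Z[\Omega_a],\qquad P:=\Z[\Omega]=P_1\oplus\dots\oplus P_r
\]
be the permutation modules. A {\em lattice} will mean a $\Gamma$-module
which is free of finite rank over $\Z$. We consider the following condition
on a module $Q$:
\begin{equation}\label{eq:E}
  \Hom_\Gamma(\Lambda,Q)=\Ext^1_\Gamma(\Lambda,Q)=0
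  \quad\text{for every lattice $\Lambda$}.
\end{equation}
It implies that if $\Pi_0\subset\Pi$ are modules and $\Pi/\Pi_0$ is a
lattice, then every homomorphism $\Pi_0\to Q$ extends uniquely to $\Pi$.

\begin{lem}\label{lem:module}
Each $P_a$ satisfies \eqref{eq:E}, and $\Hom_\Gamma(P,P_a)$ is infinite
cyclic, generated by the projection.
\end{lem}

\begin{proof}
The image of a lattice in $P_a$ is supported on a finite invariant subset of
$\Omega_a$, and so is zero. An element of $P$ fixed by the stabilizer of
$\omega$ is a multiple of $\omega$. This gives the assertions on $\Hom$.

Let $H$ be the stabilizer of some $\omega\in\Omega_a$, and put
$B_H:=H\backslash\tilde B$. By Poincar\'e duality and Shapiro's lemma,
\[
 \Ext^1_\Gamma(\Lambda,P_a)=H^1(B;\Lambda^*\otimes P_a)
   \cong H_{m-1}(B_H,\partial B_H;\Lambda^*).
\]
The boundary of $B_H$ consists of $H\backslash\omega$, whose inclusion is a
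homotopy equivalence, and of a union $E$ of contractible components. Thus
the last group is $H_{m-2}(E;\Lambda^*)$, which vanishes because $m\ge3$.
\end{proof}

\section{Local structure}\label{sec:local}

A {\em pure F-structure} on $M$ is a locally constant sheaf of commuting
vector fields which, on the covering where it becomes constant, is the Lie
algebra of an effective torus action. It has {\em positive rank} if this
action has no fixed point. A {\em pure polarization} is a nonzero locally
constant subsheaf whose nonzero germs vanish nowhere. We call a structure
{\em pure polarized} if it has one. See \cite{CG1} for these notions and
\cite{Br} for standard facts on compact group actions.

Let $G:=SO(n)$ if $M$ is orientable and $G:=O(n)$ otherwise. We fix a
bi-invariant metric on $O(n)$ and give the $G$-bundle of orthonormal frames
its canonical metric. We use the fibration theorem in the following form
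(see also \cite[Theorem 3.5 and Proposition 3.6]{Ro2}).

\begin{thm}[\cite{Fu}, \cite{CFG}]\label{thm:CFG}
Let $g_j$ be metrics on a closed $n$-manifold $M$ with $|K|\le1$, with
uniformly bounded diameter, and with volume tending to zero. After passing
to a subsequence and replacing the $g_j$ by uniformly equivalent metrics,
there are a closed Riemannian $G$-manifold $Y$, a constant $C$, and
$G$-equivariant bundle maps $\eta_j:F_j\to Y$ from the frame bundles of
$g_j$, such that
\begin{enumerate}
 \item the fibers of $\eta_j$ are nilmanifolds of positive dimension whose
  intrinsic diameters tend to zero uniformly$;$
 \item they are the orbits of the lift to $F_j$ of a locally constant sheaf
  of nilpotent Lie algebras of Killing fields of $g_j;$
 \item their second fundamental forms are bounded by $C$, and $d\eta_j$ is
  $C$-bi-Lipschitz on their normal spaces.
\end{enumerate}
\end{thm}

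In this section $\Gamma$ denotes $\pi_1(M)$, acting on the universal cover
$\tilde M$.

\begin{defn}
A smooth effective action of a torus $T$ on $\tilde M$ is {\em admissible}
if it has no fixed point and is normalized by $\Gamma$.
\end{defn}

In this case $\Gamma$ acts by conjugation on $T$ and on its Lie algebra
$\ft$. If the metric is invariant, $T$ acts freely on the frame bundle
$\tilde F$ of $\tilde M$. For $\xi\in\ft$ and $x\in\tilde M$, let $|\xi|_x$
be the length of the corresponding vector field on $\tilde F$ at a frame
over $x$. It does not depend on the frame, and it defines the flat metric of
the $T$-orbit of that frame.

\begin{lem}\label{lem:torus}
In Theorem \ref{thm:CFG}, suppose that $n\ge3$ and that $\Gamma$ is a
non-elementary hyperbolic group. Then for large $j$ the sheaf generates an
admissible isometric action of a torus $T_j$, and the fibers of $\eta_j$ are
flat tori $T_j/(T_j\cap\Gamma)$. Moreover
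\begin{equation}\label{eq:distort}
    |\gamma\xi|_x\le e^{C\,d(x,\gamma x)}\,|\xi|_x
    \qquad(\gamma\in\Gamma,\ \xi\in\ft_j,\ x\in\tilde M).
\end{equation}
\end{lem}

\begin{proof}
The map $\pi_1(F_j)\to\Gamma$ has kernel of order at most two and image of
index at most two. So $\pi_1(F_j)$ has no infinite normal nilpotent
subgroup, and the fundamental group of a fiber has finite image in it. By
the homotopy sequence, this torsion free nilpotent group contains a quotient
of $\pi_2(Y)$ with finite index, and hence is abelian.

Thus the fibers are tori and have compact lifts to $\tilde F_j$. The sheaf
is constant on $\tilde M$ and generates a torus $T_j$ of isometries
normalized by $\Gamma$. Since an isometry is determined by its value on one
frame, the stabilizer in $\Gamma$ of a $T_j$-orbit of frames is
$T_j\cap\Gamma$. If $T_j$ fixed a point, some fiber would be isometric to a
nontrivial subtorus of $G$. This contradicts (1) for large $j$.

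The vector field of $\xi$ on $\tilde F_j$ has constant length along each
orbit. For a normal vector $u$ we have
$u|\xi|^2=-2\langle\nabla_\xi\xi,u\rangle$. By (3), $\log|\xi|_x$ is
$C$-Lipschitz in $x$ for $\xi\ne0$. Since $|\gamma\xi|_{\gamma x}=|\xi|_x$,
\eqref{eq:distort} follows.
\end{proof}

Now suppose that $M$ is orientable and $\Gamma$ is torsion free. Take any
admissible action of a torus $T$ and a metric invariant under $T$ and
$\Gamma$. The finite group $T\cap\Gamma$ is trivial, so the frame bundle $F$
of $M$ fibers over $Y:=T\Gamma\backslash\tilde F$ with fiber $T$. In the
situation of Lemma \ref{lem:torus}, this bundle is $\eta_j$. Fix a
$4$-connected Stiefel manifold $V$ on which $G$ acts freely, and put
\[
     M':=F\times_G V,\qquad Y':=Y\times_G V,\qquad \Pi:=\pi_2(Y').
\]
Then $\pi_i(M')=\pi_i(M)$ for $i\le4$, and $M'\to Y'$ is a bundle with fiber
$T$. The fiber lifts to the universal cover. Hence $\pi_1(Y')\cong\Gamma$
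and $\pi_3(Y')\cong\pi_3(M)$, and there is an exact sequence of
$\Gamma$-modules
\begin{equation}\label{eq:seq}
   0\longrightarrow\pi_2(M)\longrightarrow\Pi
    \overset{\partial}{\longrightarrow}\pi_1(T)\longrightarrow0 .
\end{equation}
Along a collapsing sequence, the space $Y'$ does not depend on $j$.

\section{Gluing}\label{sec:glue}

Let a discrete group $\Delta$ act properly and cocompactly on a simply
connected manifold $\tilde B$ with boundary, and freely on
$\partial\tilde B$. Let it also act on $T^2=\R^2/\Z^2$ by affine maps, with
linear part $\rho$. We assume that
\begin{enumerate}
 \item the diagonal action on $\tilde B\times T^2$ is free;
 \item each component $\omega$ of $\partial\tilde B$ is simply connected,
   and $\rho$ maps its stabilizer into $\{\pm1\}$.
\end{enumerate}
Choose representatives $\omega_1,\dots,\omega_r$ of the orbits of boundary
components. For a primitive vector $v\in\Z^2$, put
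$v_{\gamma\omega_a}:=\rho(\gamma)v$. This is well defined up to sign, and
exactly if $\rho$ is trivial on the stabilizers.

Let $N_v$ be obtained from $\tilde B\times T^2$ by collapsing the circles
parallel to $v_\omega$ in each torus over $\omega$, for every $\omega$. This
amounts to gluing in a cap $\omega\times D^2\times S^1$ with meridian
$v_\omega$. The group $\Delta$ acts freely on $N_v$, and
\[
    M_v:=\Delta\backslash N_v
\]
is a closed manifold. By van Kampen's theorem,
\begin{equation}\label{eq:pi1}
    \pi_1(N_v)=\Z^2\big/\textstyle\sum_\omega\Z v_\omega .
\end{equation}

\begin{lem}\label{lem:metric}
There are constants $D$ and $c$, independent of $v$, such that
$\MinVol_D(M_v)\le c\,|v|^{-2}$.
\end{lem}

\begin{proof}
Take an invariant metric $g_B$ on $\tilde B$ which has the form
$g_\partial+ds^2$ on a collar $\partial\tilde B\times[0,1]$. By a partition
of unity and (2), there is a $\rho$-equivariant family $h_b$,
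$b\in\tilde B$, of inner products on $\R^2$ which is the standard one on the
collars of $\omega_1,\dots,\omega_r$. Outside the collars we use the metric
$g_B+|v|^{-2}h_b$.

Over the collar of $\omega_a$, take linear coordinates $(x,y)$ on $\R^2$,
orthonormal for $|v|^{-2}h_b$, in which $v=(1,0)$. There we use
\[
     g_\partial+ds^2+\varphi(s)^2dx^2+dy^2 .
\]
Here $\varphi:(0,1]\to(0,1]$ is a fixed smooth function equal to $2\pi s$
near $0$ and to $1$ near $1$. This metric is smooth on $N_v$ and invariant
under the translations and the map $-1$ of $T^2$. So it extends
equivariantly to the other collars, and we obtain a metric on $M_v$.

Its local isometry types do not depend on $v$, and hence its curvature is
bounded independently of $v$. Every path in $\tilde B$ has a lift of the
same length, and the fibers have diameter $O(|v|^{-1})$. So the diameter is
bounded. The volume is a constant times $|v|^{-2}$. A fixed rescaling gives
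$|K|\le1$.
\end{proof}

Now let $n\ge5$. We apply the construction to the manifold $B$ of Lemma
\ref{lem:base} with $m=n-2$, letting $\Delta=\Gamma$ act linearly on $T^2$.
We write $\Z^2_\rho$ for $\Z^2$ with this action, and set
\[
  R:=\ker(P\to\Z^2_\rho,\ \omega\mapsto v_\omega),\qquad
  I:=\ker(P\to\Z,\ \omega\mapsto1).
\]
Both maps are surjective.

\begin{lem}\label{lem:homology}
The manifold $M=M_v$ is orientable and has fundamental group $\Gamma$. As
$\Gamma$-modules, $\pi_2(M)=R$ and $H_3(\tilde M)=I$. Moreover
$H_i(\tilde M)=0$ for $i\ge4$.
\end{lem}

\begin{proof}
Both $B$ and the torus bundle are orientable. Since $\rho$ is onto,
\eqref{eq:pi1} shows that $\tilde M=N_v$. The space $\tilde B$ and its
boundary components are contractible. So the homology of $\tilde M$ relative
to the complement of the caps is $P$ in degrees two and three, and zero
otherwise. It is generated by the meridian disks and by the solid tori. The
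exact sequence of the pair reads
\[
 0\to H_3(\tilde M)\to P\to H_2(T^2)\to H_2(\tilde M)\to P\to H_1(T^2)\to0,
\]
and the two maps out of $P$ are those above.
\end{proof}

\section{Noncollapsing in dimensions at least five}\label{sec:high}

Let $M=M_v$ be as in Lemma \ref{lem:homology}.

\begin{lem}\label{lem:dim}
A torus $T$ acting admissibly on $\tilde M$ has dimension at most two.
\end{lem}

\begin{proof}
We use rational coefficients. Let $q:\tilde M\to\tilde B$ be the projection.
Under Poincar\'e duality, the map
$q^*:H_c^{m-1}(\tilde B)\to H_c^{m-1}(\tilde M)$ sends an arc joining
$\omega$ to $\omega'$ to its preimage. The class of this preimage in
$H_3(\tilde M)$ is $\pm(\omega'-\omega)$. So $q^*$ has infinite rank.

Being torsion free, $\Gamma$ acts freely, properly and cocompactly on
$X:=\tilde M/T$. Since $\tilde B$ is contractible, $q$ factors through $X$
up to an equivariant homotopy, and such a homotopy is proper. Therefore
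$H_c^{m-1}(X)$ is infinite-dimensional.

On the other hand, the principal orbits form a connected manifold of
dimension $d=n-\dim T$ whose complement in $X$ has smaller dimension. Thus
$H_c^i(X)=0$ for $i>d$ and $\dim H_c^d(X)\le1$. It follows that $d\ge m$.
\end{proof}

The next lemma, proved in Section \ref{sec:lemma}, is stated in a form that
also serves for Theorem \ref{thm:nopol}.

\begin{lem}\label{lem:key}
Let $M$ be any closed orientable manifold with torsion free fundamental
group $\Gamma$, and let $\rho:\Gamma\to SL(2,\Z)$ be surjective. Assume that
\begin{enumerate}
 \item[(a)] $H_i(\tilde M;\Q)=0$ for $i\ge4$, and $H_3(\tilde M;\Q)$ has no
   nonzero finite-dimensional submodule$;$
 \item[(b)] $\pi_2(M)$ is contained in a module $Q$ satisfying \eqref{eq:E},
   with quotient $\Z^2_\rho$.
\end{enumerate}
Let a torus $T$ of dimension at most two act admissibly on $\tilde M$, and
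let $\psi:\Pi\to Q$ be the extension of the inclusion of $\pi_2(M)$ along
\eqref{eq:seq}. Then
\begin{enumerate}
 \item $\psi$ is injective$;$
 \item $\ft\cong\Z^2_\rho\otimes\R$ as $\Gamma$-modules$;$
 \item some circle subgroup of $T$ has a fixed point.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n\ge5$, assuming Lemma
\ref{lem:key}]
By Lemma \ref{lem:metric}, it suffices to show that $M=M_v$ does not
collapse with bounded diameter, for any fixed $v$. Suppose that it does, and
take $\eta_j:F_j\to Y$ and $T_j$ as in Lemma \ref{lem:torus}. By Lemmas
\ref{lem:module}, \ref{lem:homology} and \ref{lem:dim}, Lemma \ref{lem:key}
applies to every $T_j$ with $Q=P$.

We first find an element of $\Pi$ whose image has a definite length. For one
value of $j$, take a circle in $T_j$ fixing a point. It moves a frame at
that point along the orbit of a circle $S\subset G$. So $S$ fixes a point
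$y\in Y$. We keep $S$ and $y$ from now on, and denote the length of $S$ by
$\ell$. Choose $e\in V$ and a disk $\delta$ in $V$ bounded by $Se$. The disk
$[y,\delta]$ in $Y'$ has constant boundary and defines an element
\[
      \sigma\in\Pi=\pi_2(Y',[y,e]).
\]
For arbitrary $j$ and $u_j\in\eta_j^{-1}(y)$, this disk lifts to
$[u_j,\delta]$. Hence the boundary map $\partial_j$ of \eqref{eq:seq} sends
$\sigma$ to the class of the loop $u_jS$ in the fiber. As $S$ commutes with
$T_j$, it acts on the fiber by translations, and this loop is a geodesic.
Writing $|\cdot|_j$ for the norm on $\ft_j$ given by the flat torus
$\eta_j^{-1}(y)$, we get
\begin{equation}\label{eq:ell}
     |\partial_j\sigma|_j=\ell .
\end{equation}

Next we make $\ker\partial_j$ independent of $j$. Each $j$ gives an
isomorphism $\pi_1(Y')\cong\Gamma$, which can be changed by any inner
automorphism by changing the path to the base point of $M$. By
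\eqref{eq:out}, we may pass to a subsequence for which these isomorphisms
coincide. Then $\Pi$ is a single $\Gamma$-module, and we have injections
$\psi_j:\Pi\to P$ with $\psi_j(\ker\partial_j)=R$. By Lemma
\ref{lem:module}, restriction to $R\cong\ker\partial_j$ gives isomorphisms
\[
  \Hom_\Gamma(\Pi,P_a)\cong\Hom_\Gamma(R,P_a)\cong\Hom_\Gamma(P,P_a)=\Z .
\]
The $a$-th component of $\psi_j$ corresponds to the projection, and so it
generates the group on the left. That group does not involve $j$. Hence
there are at most $2^r$ possibilities for $\psi_j$, and we may assume
$\psi_j=\psi$ for all $j$. Now $\partial_j$ identifies the fixed lattice
$L:=\Pi/\psi^{-1}(R)$ with $\pi_1(\eta_j^{-1}(y))$. We regard the
$|\cdot|_j$ as norms on $L\otimes\R\cong\Z^2_\rho\otimes\R$, and fix one
more norm $|\cdot|$ on this plane.

Since $G$ is connected, each $\gamma\in\Gamma$ is represented by a loop in
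$Y$ at $y$. By Theorem \ref{thm:CFG}, its lift normal to the fibers can be
closed up to a loop in $F_j$ of length bounded independently of $j$. By
\eqref{eq:distort}, the operator norms $\|\rho(\gamma)\|_j$ are bounded. The
matrices $\rho(\gamma)$ span all endomorphisms of the plane. Hence there is
a constant $C_1$ such that $\|E\|_j\le C_1\|E\|$ for every endomorphism $E$
and every $j$.

Let $\bar\sigma\in L$ be the class of $\sigma$. Given $0\ne\lambda\in L$,
choose $E$ with $E\lambda=\bar\sigma$ and $\|E\|=|\bar\sigma|/|\lambda|$.
Then \eqref{eq:ell} yields
\[
      |\lambda|_j\ge\frac{\ell}{C_1|\bar\sigma|}\,|\lambda| .
\]
So the flat tori $\eta_j^{-1}(y)$ have injectivity radii bounded away from
zero. This contradicts Theorem \ref{thm:CFG} (1).
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:lemma}

We keep the hypotheses of Lemma \ref{lem:key}.

\begin{slem}\label{slem:H3}
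If $Z$ is a simply connected $T$-manifold and $f:Z\to\tilde M$ is a smooth
equivariant map, then $f_*:H_3(Z;\Q)\to H_3(\tilde M;\Q)$ is nonzero.
\end{slem}

\begin{proof}
Let $\xi\in\ft$ generate a dense subgroup of $T$. Its vector field on
$\tilde M$ has no zero, so there is an invariant one-form $\alpha$ with
$\alpha(\xi)=1$. Let $\mathcal A$ be the complex of $T$-invariant forms on
$\tilde M$, and let $\mathcal B\subset\mathcal A$ be the kernel of the
contraction $\iota_\xi$. The sequence
\[
  0\to\mathcal B^{*}\to\mathcal A^{*}
     \overset{\iota_\xi}{\to}\mathcal B^{*-1}\to0
\]
is exact, and gives exact sequences
\[
  H^{i+1}(\tilde M;\R)\to H^i(\mathcal B)\to H^{i+2}(\mathcal B).
\]
By (a), the second map is injective for $i\ge3$. As $\mathcal B$ vanishes in
high degrees, $H^4(\mathcal B)=0$. Now $d\alpha\in\mathcal B^2$, and hence
$d\alpha\wedge d\alpha=d\theta$ for some $\theta\in\mathcal B^3$. The form
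$\beta:=\alpha\wedge d\alpha-\theta$ is closed and invariant, and
$\iota_\xi\beta=d\alpha$.

If $f_*=0$, then $f^*\beta=d\mu$, and by averaging we can take $\mu$
invariant. The invariant one-form $f^*\alpha+\iota_\xi\mu$ is then closed. It
is therefore the differential of an invariant function and vanishes on
$\xi$. But its value on $\xi$ is one.
\end{proof}

Let $N:=\ker\psi$. Since $N\cap\pi_2(M)=0$, the map $\partial$ embeds $N$ in
$\pi_1(T)$. Moreover $\psi$ induces an embedding
\begin{equation}\label{eq:embed}
     \pi_1(T)/\partial N\longrightarrow Q/\pi_2(M)=\Z^2_\rho .
\end{equation}
Note that $\Z^2_\rho$ has no submodule of rank one.

Suppose that $N\ne0$. As $\dim T\le2$, the left side of \eqref{eq:embed} has
rank at most one, and hence is zero. So $\partial:N\to\pi_1(T)$ is an
isomorphism. Take an open manifold $W$ homotopy equivalent to a wedge of
$\dim T$ two-spheres, and a smooth map from $W$ to the universal cover
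$\tilde Y'$ which sends $\pi_2(W)$ isomorphically onto $N$. Let $Z\to W$ be
the pull-back of the principal $T$-bundle $\tilde F\times_GV\to\tilde Y'$.
It comes with an equivariant map $f:Z\to\tilde M$.

By the homotopy sequence, $Z$ is $2$-connected. Hence
$H_3(Z)=\pi_3(Z)=\pi_3(W)$, and this group is rationally spanned by
Whitehead products. The image of $f_*$ is therefore spanned by the image of
$N\otimes N$ under the composite
\[
  \Pi\otimes\Pi\longrightarrow\pi_3(Y')\cong\pi_3(M)
    \longrightarrow H_3(\tilde M;\Q)
\]
of the Whitehead product and the Hurewicz map. This composite is
$\Gamma$-equivariant and $N$ is a lattice. So the image of $f_*$ is a
finite-dimensional submodule, and it vanishes by (a). This contradicts
Sublemma \ref{slem:H3}, and (1) is proved. Since $T$ is nontrivial, (2)
follows from \eqref{eq:embed}.

Suppose finally that $T\cong T^2$ acts with finite isotropy groups. The
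rational cohomology of the Borel construction $\tilde M_T$ is then that of
$\tilde M/T$, and there is a largest degree $d$ in which it is nonzero. In
the spectral sequence of the principal $T$-bundle over $\tilde M_T$, the
term $E_2^{d,2}$ survives. Thus $H^{d+2}(\tilde M;\Q)\ne0$, and $d\le1$ by
(a). But then $E_2^{0,1}=H^1(T;\Q)$ survives too, although $\tilde M$ is
simply connected. This proves (3). \qed

\section{Noncollapsing in dimension four}\label{sec:four}

Let $\tilde B$ be the universal cover of the M\"obius band with one cone
point of order three. The deck group is
\[
    \Delta=\langle a,c\mid c^3=1\rangle=\Z*\Z_3,
\]
and the boundary is represented by $a^2c$. Let $\Delta$ act on
$T^2=\C/\Z[i]$ by $a(z)=iz$ and $c(z)=z+1/3$. The assumptions of Section
\ref{sec:glue} hold.

For a prime $p\equiv1\pmod4$, choose $v\in\Z[i]$ with $|v|^2=p$, and put
$M:=M_v$ and $\Gamma:=\pi_1(M)$. By \eqref{eq:pi1} there is an exact
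sequence
\[
    1\to A\to\Gamma\to\Delta\to1,\qquad A=\Z[i]/(v)\cong\Z_p .
\]
Since $a$ acts on $A$ as multiplication by $i$,
\begin{equation}\label{eq:four}
  \text{the image of $\Gamma$ in $\mathrm{Aut}(A)$ is cyclic of order four.}
\end{equation}
The group $\Gamma$ is virtually free with infinitely many ends, and $A$ is
its maximal finite normal subgroup.

Let a torus $T$ act admissibly on $\tilde M$, and put $X:=\tilde M/T$. This
space is simply connected, and $\Gamma$ acts on it properly and cocompactly.
So $X$ has infinitely many ends. An orbit space of dimension at most one has
at most two ends, and hence $\dim T\le2$.

As $GL(2,\Z)$ has no element of order $p$, the group $A$ commutes with $T$.
If $A$ acts trivially on $X$, a generator acts on each principal orbit by an
element of $T$ of order $p$, and by continuity this element does not depend
on the orbit. Thus
\begin{equation}\label{eq:inT}
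  \text{$A\subset T$ if $A$ acts trivially on $X$.}
\end{equation}

\begin{ass}\label{ass:circle}
$T$ is not a circle.
\end{ass}

\begin{proof}
Suppose that it is. Then $\Gamma$ acts on $T$ by $\pm1$. By \eqref{eq:four}
and \eqref{eq:inT}, $A$ acts effectively on $X$. The isotropy groups of $T$
act on their slices by rotations, so $X$ is a three-manifold. Its quotient
by an orientation preserving free subgroup of finite index in $\Gamma$ is a
connected sum of copies of $S^1\times S^2$, by the prime decomposition and
Perelman's proof of the Poincar\'e conjecture (see \cite{MT}). The end
compactification of $X$ is therefore $S^3$, with the ends forming a Cantor
set, and the action of $\Gamma$ extends to it.

The finite normal subgroup $A$ moves the points of $X$ a bounded distance,
and so fixes every end. By Smith's theorem \cite{Sm}, the fixed set of a
homeomorphism of $S^3$ of odd prime order is empty or a simple closed curve.
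Thus $A$ fixes exactly a simple closed curve, whose complement $U$ is
$\Gamma$-invariant and has $H_1(U)=\Z$.

This curve contains a point of $X$. Over that point, the isotropy group of
$A\times T$ is a finite abelian subgroup of $SO(3)$ of order divisible by
$p$, hence a cyclic group of rotations. So $A$ acts near the point by
rotations. A small invariant meridian generates $H_1(U)$, and it covers $p$
times a loop $\nu$ in $U/A$. In the exact sequence
\[
     H_1(U)\to H_1(U/A)\to A\to0,
\]
$\nu$ maps to a generator of $A$. Hence $\nu$ generates $H_1(U/A)$, and this
group is infinite by the transfer. So $\Gamma$ acts by $\pm1$ on $H_1(U/A)$
and on its quotient $A$, contrary to \eqref{eq:four}.
\end{proof}

\begin{ass}\label{ass:square}
The image of $\Gamma$ in $GL(\ft)$ is generated by an element $J$ with
$J^2=-1$. There is an isotropy circle of $T$ whose class $w$ satisfies
$\pi_1(T)=\Z w\oplus\Z Jw$.
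\end{ass}

\begin{proof}
We know that $T\cong T^2$. By the slice theorem, $X$ is a surface whose
boundary points have circles as isotropy groups. The exceptional orbits give
isolated interior cone points. The orbifold fundamental group of $X$ is the
free product of the groups of the cone points, and it is a quotient of
$\pi_1(\tilde M)=1$. So there are no cone points. The part of $\tilde M$
over the interior of $X$ is then homotopy equivalent to $T$. By van Kampen's
theorem,
\begin{equation}\label{eq:generate}
   \text{the isotropy circles generate $\pi_1(T)$.}
\end{equation}

The effective quotient of $\Gamma$ acting on $X$ is the fundamental group of
a compact two-orbifold and has infinitely many ends. It is thus a
non-elementary discrete group of isometries of $\mathbb H^2$, and has no
nontrivial finite normal subgroup. So it equals $\Delta$, and $A\subset T$
by \eqref{eq:inT}. In particular the action of $\Gamma$ on $T$ factors
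through $\Delta$. Since $\Delta=\Z*\Z_3$, the orbifold $\Delta\backslash X$
is an annulus or a M\"obius band, with one cone point of order three.

Let $c'\in\Delta$ be a rotation of order three. A lift of $c'$ to $\Gamma$
acts on a two-dimensional $T$-orbit as an affine map without fixed points.
Its linear part cannot have order three, so $c'$ acts trivially on $T$.

Let $b\in\Delta$ preserve a boundary component of $X$, with isotropy circle
$S$. Then $b$ acts on $T/S$ by a sign. Since $A$ acts freely on $\tilde M$,
it embeds in $T/S$. Hence $b$ acts on $A$ by the same sign.

For the annulus, $\Delta$ is generated by such elements $b$ and $c'$, which
is impossible by \eqref{eq:four}. So we have a M\"obius band, and $\Delta$
has generators $a',c'$ with $b=a'^2c'$. Let $J$ be the action of $a'$ on
$\ft$. By \eqref{eq:four}, $b$ acts on $A$ by $-1$, and so $J^2$ has the
eigenvalue $-1$. The eigenvalues of $J$ are then $\pm i$, and $J^2=-1$. The
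M\"obius band has connected boundary, so the only isotropy circles are $S$
and $JS$. Now apply \eqref{eq:generate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n=4$]
By Lemma \ref{lem:metric}, $\MinVol_D(M)$ tends to zero as $p\to\infty$. Fix
$p$, and suppose that $M$ collapses with bounded diameter. Apply Assertion
\ref{ass:square} to a torus $T=T_j$ of Lemma \ref{lem:torus}. The constants
below do not depend on $j$.

Let $x$ be a point fixed by the circle with class $w$. Then $|w|_x$ is the
length of a circle subgroup of $G$, so $|w|_x\ge\ell_0>0$. The group
$\Gamma$ is generated by elements moving $x$ by at most $3\diam(M,g_j)$, and
one of them acts on $\ft$ as $\pm J$. By \eqref{eq:distort},
$\|J\|_x\le C_2$.

The finite normal subgroup $T\cap\Gamma$ lies in $A$. So a nonzero vector of
the lattice of the fiber $T/(T\cap\Gamma)$ has the form
$\lambda=p^{-1}(k+lJ)w$ with integers $k,l$. From
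$(k-lJ)\lambda=p^{-1}(k^2+l^2)w$ we obtain
\[
   |\lambda|_x\ge\frac{(k^2+l^2)\,\ell_0}{p\,(|k|+C_2|l|)}
              \ge\frac{\ell_0}{p\,(1+C_2)} .
\]
This contradicts Theorem \ref{thm:CFG} (1) for large $j$.
\end{proof}

\begin{rem}
In this example we may take $h_b$ constant in Lemma \ref{lem:metric}. The
universal covers of the $M_v$ are then all isometric, since their tori
$\C/v\Z[i]$ are unit squares. So the theorem of \cite{CR1} on noncollapsed
universal covers does need a restriction on the torsion of $\pi_1$, even if
one allows arbitrary F-structures.
\end{rem}

\section{Collapsing without a pure polarization}\label{sec:nopol}

\begin{proof}[Proof of Theorem \ref{thm:nopol}]
Let $\hat B$ be the double of the three-manifold of Lemma \ref{lem:base}. It
is closed and hyperbolic, and $\Gamma:=\pi_1(\hat B)$ has a surjection
$\rho$ onto $SL(2,\Z)$. Let $B$ be $\hat B$ minus an open ball, and apply
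Section \ref{sec:glue} to its universal cover, with $\Delta=\Gamma$ acting
linearly on $T^2$. The boundary components of $\tilde B$ are two-spheres, on
which $\Gamma$ acts simply transitively.

Dragging the ball around a loop of $\hat B$ gives a $\Gamma$-equivariant
diffeomorphism of $\tilde B$ which takes $\omega_1$ to any prescribed
$\gamma\omega_1$. Its product with the identity of $T^2$ induces a
diffeomorphism $M_{\rho(\gamma)v}\to M_v$. As $SL(2,\Z)$ is transitive on
primitive vectors, all the $M_v$ are diffeomorphic to one manifold $M$. By
Lemma \ref{lem:metric}, $M$ collapses with bounded diameter.

We check the hypotheses of Lemma \ref{lem:key}. As before, $M$ is orientable
and $\tilde M=N_v$. Now $\tilde B$ is homotopy equivalent to a wedge of
two-spheres, with $H_2(\tilde B)=\Z\Gamma$. The relative homology of the
caps $S^2\times D^2\times S^1$ is $\Z\Gamma$ in each of the degrees
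$2,3,4,5$. Define $R,I\subset\Z\Gamma$ as in Section \ref{sec:glue}. In the
exact sequence of the pair, the boundary map from degree five is bijective.
The one from degree four is injective, with cokernel
$\bigoplus_\omega\Z^2/\Z v_\omega\cong\Z\Gamma$. Hence $H_i(\tilde M)=0$ for
$i\ge4$, and there are exact sequences
\[
  0\to\Z\Gamma\to H_3(\tilde M)\to I\to0,\qquad
  0\to H_2(\tilde B)\to H_2(\tilde M)\to R\to0 .
\]
This gives (a). The projection to $\tilde B$ splits the second sequence, so
$\pi_2(M)$ lies in $Q:=\Z\Gamma\oplus\Z\Gamma$ with quotient $\Z^2_\rho$.
Condition \eqref{eq:E} holds for $Q$ because $H_c^i(\mathbb H^3)=0$ for
$i=0,1$. This gives (b).

Suppose that $M$ has a pure polarized F-structure. The lattice of its torus
$T$ maps to an abelian normal subgroup of $\Gamma$, which must be trivial.
So the action lifts to an admissible action on $\tilde M$. If $\dim T\ge3$,
then $\tilde M/T$ is a simply connected manifold, possibly with boundary, of
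dimension at most two \cite[Chapter IV]{Br}. The group $\Gamma$ acts on it
freely and cocompactly, which is impossible for a closed hyperbolic
three-manifold group. Thus Lemma \ref{lem:key} applies. By (2), the
polarization is all of $\ft$. By (3), it contains a nonzero vector field
with a zero, a contradiction.
\end{proof}

\section{Appendix: Dimensions at most three}\label{sec:three}

The following is presumably known to experts. We include a proof because it
shows that Theorem \ref{thm:main} is sharp.

\begin{thm}\label{thm:three}
For every $D$ there is $\epsilon>0$ such that a closed manifold of dimension
$n\le3$ with $\MinVol_D(M)<\epsilon$ collapses with bounded diameter.
\end{thm}

\begin{proof}
For small $\epsilon$, $M$ has a pure F-structure of positive rank
\cite{CFG}. By \cite[Section 2]{CG1}, it suffices to find a nonzero subspace
of its stalk $\ft$ which is invariant under the monodromy and meets every
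isotropy algebra trivially. If the torus acts locally freely, we take $\ft$.

Otherwise $n=3$ and $\dim\ft=2$, and $M$ is the union of tubular
neighborhoods of a circle orbit $O_1$ and of another orbit $O_2$. As $O_1$
has codimension two, $\pi_1(O_2)$ maps onto $\pi_1(M)$. So the monodromy
group is the one along $O_2$, and is finite.

If $O_2$ is a torus or a Klein bottle, this group is trivial or generated by
a reflection. Then there are two invariant lines, and at most one of them is
an isotropy line. If $O_2$ is a circle, the monodromy acts trivially on the
quotient of $\ft$ by either isotropy line. When the monodromy is trivial, we
take any other line. When it is not, it is generated by a reflection whose
$(-1)$-eigenspace is the only isotropy line, and we take the fixed line.
\end{proof}

\end{document}
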